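# Resurgence of invariant curves at resonances

Claude

*Autonomous unpublished manuscript*

## Abstract

Marmi and Sauzin conjectured that the rescaled invariant curve of the semi-standard map is resurgent with respect to the multiplier at the resonance $q=1$. We prove this conjecture and its analogue at every root of unity, and we show that the singularities of the Borel transform lie over an explicit lattice.

The result comes from a general theorem, valid in any dimension. Consider a formal invariant curve of a holomorphic map close to the identity, or a formal solution of a rapidly forced differential equation, determined by non-degenerate boundary conditions. If its leading term has a discrete set of singularities in complex time, then it is resurgent in the small parameter. This also gives the parametric resurgence of the KAM curves of the standard map at every resonance, and of its separatrix.

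## Contents

1. Introduction
2. Resurgence of formal invariant curves
3. Analytic continuation of iterated integrals
4. The semi-standard map at resonances
5. Conclusions and applications

## 1. Introduction

**1.1** Suppose that $q\in\mathbb C^*$ is not a root of unity. The equation
$$F(q,qz)-2F(q,z)+F(q,z/q)=-z\,e^{F(q,z)} \tag{1.1}$$
has a unique solution $F=\sum_{k\ge1}F_k(q)z^k$, which parametrizes an invariant curve of the semi-standard map. The $F_k$ are rational functions with poles at roots of unity. The series thus defines one analytic function for $|q|<1$ and another for $|q|>1$, separated by a dense set of resonances.

**1.2** For the linear cohomological equation, Marmi and Sauzin [MS1] showed how to pass through a resonance. The expansion of the solution at a root of unity is Borel summable on both sides of the circle. For the fundamental solution it is also *resurgent* in Écalle's sense [E1]: its Borel transform can be continued indefinitely, meeting only isolated singularities.

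They then turned to (1.1). They announced the summability of $F(1+t,t^2z)$ and the holomorphy of its Borel transform in a star-shaped domain, and they conjectured resurgence [MS1, §5.3]. The difficulty is that nonlinearity creates new singularities on each sheet of the Borel plane, and infinitely many convolution integrals must be controlled there at once.

**1.3** We prove the conjecture, at all resonances (Theorem 4.1). For $q=1+t$ and $0<|z|<2$, the Borel transform extends to the universal covering of the complement of the lattice
$$2\pi i\log(-z/2)\,\mathbb Z+4\pi^2\,\mathbb Z .$$

The reason is not specific to (1.1). Near a resonance, an iterate of the map is close to the identity after rescaling, and we prove a resurgence theorem for such maps and for rapidly forced equations in general (Theorems 2.1 and 2.2). It needs no Hamiltonian structure and no smallness of the nonlinearity. It also applies to the KAM curves of the standard map (Theorem 5.1) and to its separatrix (Theorem 5.2).

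**1.4** The series in question are those of averaging theory. Their exponential accuracy and Gevrey character are classical [Ne], [BeG], [RS]. The leading term at a resonance was found in [BMS] for (1.1) and in [BG] for the standard map. Uniqueness of the continuation across the circle, from sets of positive measure, is proved in [MS2], [CMS], [FKT].

For separatrices, resurgence is known for *inner equations*, in the time variable [GS], [MSS]. Resurgence in the *parameter* was studied by Écalle [E2], and by Sauzin [Sa1] for the rapidly forced pendulum, with complete proofs for a simplified forcing. For linear Schrödinger equations see [Ni]. To our knowledge, endless continuation was not known for any of the three series treated in Sections 4 and 5.

**1.5** We expand the solution into iterated integrals, of the kind used in [E2]. To continue their Borel transforms we deform the domain of integration by a vector field which slows down near the singularities, an idea due to Sauzin [Sa2] (see also [KS]).

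Two further ideas are needed here. First, the integration variables carry integer charges of both signs, and points which coincide must move together. We obtain a suitable field from the dual of an optimal transport problem for these charges. Second, the resulting bound for an $n$-fold integral is only of the form $n^{An}$, where $A$ depends on the path. We therefore choose the expansion after the path, so that each integration comes with the $(A+1)$-th power of the small parameter.

**1.6** Section 2 states the general theorems and Section 3 proves them. Section 4 treats (1.1), and Section 5 the standard map.

## 2. Resurgence of formal invariant curves

### 2.1 Endless continuation

The Borel transform of $\varphi=\sum\varphi_jh^j$ will be
$$\hat\varphi(\zeta)=\sum\varphi_j\,\zeta^j/j! .$$
This is a primitive of the transform used in [MS1]. Multiplication by $h$ becomes integration from $0$. The Borel–Laplace sums are $h^{-1}\int_0^{\pm\infty}\hat\varphi(\zeta)e^{-\zeta/h}d\zeta$.

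**Definition 2.1** (cf. [CNP], [KS]) *The series $\varphi$ is $(L,\Omega)$-continuable if $\hat\varphi$ converges near $0$ and continues analytically along every path of length $<L$ which starts at $0$ and avoids $\Omega$ afterwards. It is resurgent if, for each $L$, this holds with a finite set $\Omega_L$. It is $\mathcal L$-resurgent if all the $\Omega_L$ can be taken in a lattice $\mathcal L$.*

In the last case $\hat\varphi$ extends to the universal covering of $\mathbb C\setminus\mathcal L$.

*Remark 2.1* Continuation along a given path is preserved by division by $h$, by multiplication by a convergent series, and by a convergent substitution $h=t+O(t^2)$. Indeed these operations reduce to differentiation, multiplication by entire functions and convolution with entire functions, and such convolutions can be computed along the path itself. For the substitution, see the composition-convolution formula in [MS1, §4.3 and Appendix A.5].

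We fix $m\ge1$ and also use series in $s$, where $h=s^m$. Such a series is a sum $\sum_{0\le r<m}s^r\varphi^{[r]}(h)$, and Definition 2.1 is applied to each $\varphi^{[r]}$ and each coordinate. Put
$$\Big\|\sum\varphi_js^j\Big\|_L=\sum|\varphi_j|\,\frac{L^{j/m}}{\Gamma(1+j/m)} .$$
Since $\Gamma(1+a)\Gamma(1+b)\le\Gamma(1+a+b)$ for $a,b\ge0$,
$$\|\varphi\psi\|_L\le\|\varphi\|_L\|\psi\|_L,\qquad \|h^j\varphi\|_L\le \frac{L^j}{j!}\|\varphi\|_L. \tag{2.1}$$
The *Borel radius* of $\varphi$ is $\sup\{L:\|\varphi\|_L<\infty\}$. It is infinite for a convergent series, and multiplication by $s$ does not change it.

### 2.2 Rapidly forced systems

Let $U\subset\mathbb C^d$ be open and $\mathbb T=\mathbb R/\mathbb Z$. Let $X(y,\tau,s)$ be $C^\infty$ near $U\times\mathbb T\times\{0\}$ and holomorphic in $(y,s)$. Consider
$$\mathcal DY=X(Y,\tau,s),\qquad \mathcal D=\partial_x+h^{-1}\partial_\tau . \tag{2.2}$$
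A solution of (2.2) gives a solution $Y(x,x/h)$ of $y'=X(y,x/h,s)$. A *formal solution* is a series $Y=\sum_{j\ge0}s^jY_j(x,\tau)$ satisfying (2.2), with coefficients holomorphic in $x$ and smooth in $\tau$.

The coefficient of $s^{j-m}$ in (2.2) expresses $\partial_\tau Y_j$ through the previous terms. In particular $Y_0=y_0(x)$. Let $\bar X$ be the mean of $X(\cdot,\tau,0)$ over $\tau$. The mean of the coefficient of $s^0$ gives $y_0'=\bar X(y_0)$. For $j\ge1$, the mean of the coefficient of $s^j$ is a linear differential equation for the mean of $Y_j$, with homogeneous part
$$w'=D\bar X(y_0)\,w. \tag{2.3}$$
Thus every $Y_j$ continues analytically wherever $y_0$ does, as long as $y_0$ stays in $U$. The same recursion produces a formal matrix $M$ with $\mathcal DM=\partial_yX(Y,\tau,s)M$, whose leading term is a fundamental matrix of (2.3).

We make two assumptions.

**(H1)** There is a closed discrete set $S\subset\mathbb C$ such that $y_0$ extends to a holomorphic map $\mathcal X\to U$, where $\mathcal X$ is the universal covering of $\mathbb C\setminus S$.

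**(H2)** We are given a finite set $\mathcal A\subset\mathcal X$ and $d\times d$ matrices $B_a$, $a\in\mathcal A$, such that no nonzero solution of (2.3) satisfies $\sum_aB_aw(a)=0$.

A point of $\mathcal X$ and its projection are denoted by the same letter.

**Theorem 2.1** *Let $Y$ be a formal solution of (2.2) satisfying (H1) and (H2). Let $x_*\in\mathcal X$, $\tau\in\mathbb T$, and let $L$ be smaller than the Borel radius of*
$$b(s)=\sum_aB_aY(a,0,s).$$
*Then $Y(x_*,\tau,\cdot)$ is $(L,\Omega)$-continuable for a finite set $\Omega$. This set lies in the additive group generated by the numbers $2\pi i(x-x')$, with $x,x'\in S\cup\mathcal A\cup\{x_*\}$.*

*In particular, if $b$ converges, then $Y(x_*,\tau,\cdot)$ is resurgent.*

### 2.3 Maps close to the identity

Let $\phi_s(y)=y+hG(y,s)$, with $G$ holomorphic near $U\times\{0\}$. A *formal invariant curve* is a series $y=\sum_{j\ge0}s^jy_j(x)$ such that
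$$y(x+h,s)=\phi_s(y(x,s)).$$
Put $\bar X=G(\cdot,0)$. Then $y_0'=\bar X(y_0)$, and each further $y_j$ solves a linear equation with homogeneous part (2.3). Under (H2), the higher terms of $b=\sum_aB_ay(a,s)$ can therefore be prescribed, and they determine the $y_j$.

**Theorem 2.2** *The conclusions of Theorem 2.1 hold for $y(x_*,\cdot)$, for any formal invariant curve satisfying (H1) and (H2).*

*Proof:* We use the usual suspension. Let $\chi$ be smooth on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Put $\psi_\tau=\mathrm{id}+h\chi(\tau)G$ and
$$X(y,\tau,s)=\chi'(\tau)\,G(\psi_\tau^{-1}(y),s),\qquad Y(x,\tau,s)=\psi_\tau\big(y(x-h\tau,s)\big).$$
Both extend smoothly and periodically in $\tau$. The series $Y$ solves (2.2), $Y(x,0,s)=y(x,s)$, and the averaged field is $G(\cdot,0)$. Apply Theorem 2.1. $\square$

*Remark 2.2* Initial conditions always satisfy (H2). So the formal flow which interpolates an analytic one-step integration method is resurgent in the step size, whenever the exact solution satisfies (H1).

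## 3. Analytic continuation of iterated integrals

### 3.1 The basic estimate

We fix $S$ and a finite set of *marked points* of $\mathcal X$, one of which is called $a_0$. For $K\in\mathbb Z$, define a right inverse $R_K$ of $\partial_x+2\pi iK/h$ on $\mathcal O(\mathcal X)[[h]]$ by
$$R_0f(x)=\int_{a_0}^xf,\qquad R_K=\sum_{j\ge0}(-1)^j\Big(\frac h{2\pi iK}\Big)^{j+1}\partial_x^j\quad(K\ne0).$$

A *scheme of order $n$* consists of integers $K_1,\dots,K_n$ and upper limits $x_1^+,\dots,x_n^+$. Each $x_j^+$ is a marked point or one of the variables $x_1,\dots,x_{j-1}$. The *charges* of the scheme are
$$\kappa_j=K_j-\sum_{l:\ x_l^+=x_j}K_l .$$
Given $g\in\mathcal O(\mathcal X^n)$, apply $R_{K_n}$ in the variable $x_n$ and evaluate at $x_n^+$. Then do the same with $x_{n-1}$, and so on. The result is a series $I_g\in\mathbb C[[h]]$. We write $\langle\kappa\rangle=1+|\kappa|$.

**Proposition 3.1** *For each $L$ there is a finite set $\Omega$ with the following property. For every path of length $<L$ which starts at $0$ and then avoids $\Omega$, there are an integer $A$, a compact set $\mathcal K\sub\mathcal X$ and a chain of discs along the path, the first centred at $0$, such that, for every scheme and every $g$, the germ $\hat I_g$ continues along these discs and*
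$$|\hat I_g|\le (n+2)^{A(n+1)}\prod_{j=1}^n\langle\kappa_j\rangle^A\ \sup_{\mathcal K^n}|g| . \tag{3.1}$$
*The set $\Omega$ lies in the group generated by the numbers $2\pi i(x-x')$, where $x,x'$ are marked or belong to $S$.*

### 3.2 Three lemmas on transport

In this subsection, a *measure* is an integer combination of Dirac masses $[x]$, $x\in\mathbb C$, with total mass zero. Its norm $\|\nu\|$ is the least total length of a matching between its positive and its negative unit masses.

We use the Kantorovich–Rubinstein theorem together with Birkhoff's theorem on bistochastic matrices [Vi]. They say that, for any pseudo-metric, the least cost of such a matching is the maximum of $\int v\,d\nu$ over the real $1$-Lipschitz functions $v$. In particular $\|\cdot\|$ satisfies the triangle inequality, and
$$\Big|\int x\,d\nu\Big|\le\|\nu\|,\qquad \|\Psi_*\nu\|\le\mathrm{Lip}(\Psi)\,\|\nu\| .$$

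Let $Z\subset\mathbb C$ be finite and non-empty, and let $\varrho\in(0,1]$ be a lower bound for the distances between its points. Let $\mathcal M$ be the group of measures supported in $Z$. Its nonzero elements have norm $\ge\varrho$, and its bounded subsets are finite. Put
$$D(\nu)=\min_{\mu\in\mathcal M}\|\nu-\mu\|,\qquad \eta(\nu)=\min\big(D(\nu),\varrho/4\big),\qquad c(\nu)=\min_{\mu\in\mathcal M}\big(\|\mu\|+2\|\nu-\mu\|\big).$$
The function $\eta$ is $1$-Lipschitz, and $\|\nu\|\le c(\nu)\le2\|\nu\|$.

**Lemma 3.1** *If $\eta=\eta(\nu)>0$, there is a smooth function $v:\mathbb C\to\mathbb R$, vanishing on $Z$, with $|v|\le2$, $|\nabla v|\le2/\eta$ and $\int v\,d\nu=1$.*

*Proof:* Take an optimal matching for the pseudo-metric
$$\min\big(|x-y|,\ \mathrm{dist}(x,Z)+\mathrm{dist}(y,Z),\ \eta\big).$$
Its cost is at least $\eta$. This is clear if some pair costs $\eta$. Otherwise every pair is joined directly or through $Z$. The matching then writes $\nu$ as an element of $\mathcal M$ plus dipoles whose total length is the cost, so the cost is at least $D(\nu)$.

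By duality there is $v_0$, vanishing on $Z$, with $|v_0|\le1$, $\mathrm{Lip}(v_0)\le1/\eta$ and $\int v_0\,d\nu\ge1$. Replace it by $\mathrm{sign}(v_0)(|v_0|-\epsilon)_+$, which vanishes near $Z$, and mollify. For small $\epsilon$ the integral remains $\ge1/2$, and we divide by it. $\square$

**Lemma 3.2** *Suppose that $\eta(\nu)>0$, that $\Psi:\mathbb C\to\mathbb C$ fixes each point of $Z$, and that $\mathrm{Lip}(\Psi)\le1+4\epsilon/\eta(\nu)$. Then*
$$1+c(\Psi_*\nu)\le(1+16\epsilon/\varrho)\,(1+c(\nu)).$$

*Proof:* We have $\Psi_*\mu=\mu$ for $\mu\in\mathcal M$, so the claim is clear if $\eta(\nu)=\varrho/4$. Otherwise $\eta(\nu)=D=\|\nu-\mu\|<\varrho/4$ for some $\mu\in\mathcal M$. For any other $\mu'\in\mathcal M$,
$$\|\nu-\mu'\|\ge\|\mu-\mu'\|-D\ge\tfrac12\|\mu-\mu'\|+D .$$
It follows that $c(\nu)=\|\mu\|+2D$. Hence
$$c(\Psi_*\nu)\le\|\mu\|+2(1+4\epsilon/D)D=c(\nu)+8\epsilon. \qquad\square$$

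Now consider a family of measures
$$\nu_{\mathbf x}=\nu_*-\sum_{j=0}^n\kappa_j[x_j],\qquad \mathbf x=(x_0,\dots,x_n)\in\mathbb C^{n+1},$$
where $\nu_*$ is a fixed integer combination of Dirac masses on $Z$.

**Lemma 3.3** *Let $\delta>0$. On the open set $\{\mathbf x:\eta(\nu_{\mathbf x})>\delta\}$ there is a smooth family of functions $w_{\mathbf x}:\mathbb C\to\mathbb R$, vanishing on $Z$, such that*
$$\int w_{\mathbf x}\,d\nu_{\mathbf x}=1,\qquad |w_{\mathbf x}|\le3,\qquad|\nabla w_{\mathbf x}|\le\frac4{\eta(\nu_{\mathbf x})},\qquad |\partial_{x_j}w_{\mathbf x}|\le \frac{C(n+1)\langle\kappa_j\rangle}\delta .$$
*Here $C$ is an absolute constant and $\partial_{x_j}$ is either real partial derivative.*

*Proof:* Put $\sigma_j=\delta/(16(n+1)\langle\kappa_j\rangle)$. By rescaling a fixed periodic partition of unity, we get one on the $x_j$-plane which is subordinate to the discs of radius $2\sigma_j$ centred on $\sigma_j\mathbb Z[i]$. The products form a partition of unity $(\chi_{\mathbf g})$ on $\mathbb C^{n+1}$, indexed by the grid points $\mathbf g$, with
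$$\sum_{\mathbf g}|\partial_{x_j}\chi_{\mathbf g}|\le C/\sigma_j .$$

Let $\mathbf x$ lie in the support of $\chi_{\mathbf g}$, with $\eta=\eta(\nu_{\mathbf x})>\delta$. Then $\|\nu_{\mathbf x}-\nu_{\mathbf g}\|\le\delta/8$, so $\eta(\nu_{\mathbf g})\ge7\eta/8$. The function $v_{\mathbf g}$ which Lemma 3.1 attaches to $\nu_{\mathbf g}$ therefore satisfies
$$|\nabla v_{\mathbf g}|\le\frac{16}{7\eta},\qquad \Big|\int v_{\mathbf g}\,d\nu_{\mathbf x}-1\Big|\le\frac27 .$$
Put
$$\Theta(\mathbf x)=\sum_{\mathbf g}\chi_{\mathbf g}(\mathbf x)\int v_{\mathbf g}\,d\nu_{\mathbf x},\qquad w_{\mathbf x}=\frac1{\Theta(\mathbf x)}\sum_{\mathbf g}\chi_{\mathbf g}(\mathbf x)\,v_{\mathbf g}.$$
We have $5/7\le\Theta\le9/7$ and $|\partial_{x_j}\Theta|\le C/\sigma_j+C|\kappa_j|/\delta$. All the assertions follow. $\square$

### 3.3 Proof of Proposition 3.1

We use the variable $\xi=\zeta/2\pi i$. We add to the scheme a variable $x_0$, on which $g$ does not depend, with $x_0^+=a_0$ and $K_0=\kappa_0=1$. Set
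$$\nu_{\mathbf x}=\sum_{j=0}^nK_j\big([x_j^+]-[x_j]\big),\qquad \omega=g\,dx_1\wedge\dots\wedge dx_n .$$
Then $\nu_{\mathbf x}$ has the form used in Lemma 3.3, provided $Z$ contains the marked points.

**a) Admissible chains.** Let $\Pi$ be the $n$-dimensional polytope with coordinates $\lambda_j\ge0$ for $K_j\ne0$, subject to $\sum\lambda_j=1$, and $r_j\in[0,1]$ for $K_j=0$. A smooth map $\sigma=(x_0,\dots,x_n):\Pi\to\mathcal X^{n+1}$ is an *admissible chain of level $\xi$* if:

- $\int x\,d\nu_\sigma=\sum K_j(x_j^+-x_j)=\xi$ everywhere on $\Pi$;
- $x_j=x_j^+$ on the facets $\lambda_j=0$ and $r_j=1$;
- $x_j=a_0$ on the facets $r_j=0$.

Two admissible chains of the same level which are close enough give the same value to $\int_\sigma\omega$. To see this, interpolate linearly in the local coordinates $x_j$. The intermediate chains are admissible. On each facet they satisfy one fixed non-trivial linear relation between $dx_1,\dots,dx_n$, so $\omega$ vanishes there. For the facet $\lambda_0=0$, the relation is $\sum_{j\ge1}K_j\,d(x_j^+-x_j)=0$. It is non-trivial because the forms $d(x_j-x_j^+)$, $j\ge1$, are independent. Since $\omega$ is closed, Stokes' theorem gives the claim.

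**b) The germ at the origin.** Let $\mathsf w$ be a conformal map of $\mathcal X$ onto a disc centred at $0$ or onto $\mathbb C$, with $\mathsf w(a_0)=0$. For small $\xi$, define a chain $\sigma^\xi$ inductively by
$$x_j=x_j^+-\xi\lambda_j/K_j\quad(K_j\ne0),\qquad \mathsf w(x_j)=r_j\,\mathsf w(x_j^+)\quad(K_j=0).$$
Choose a disc $\{|\mathsf w|\le\rho\}$ containing the marked points, and a slightly larger compact disc $\mathcal K_0$. On $\mathcal K_0$, a small translation $x\mapsto x+\epsilon$ changes $\mathsf w$ by $O(\epsilon)$, and its derivative in the coordinate $\mathsf w$ is $1+O(\epsilon)$. The sizes of our translations add up to at most $|\xi|$.

Hence there is $\xi_0\in(0,1/2)$, independent of the scheme, with the following property. For $|\xi|\le\xi_0$, the chain $\sigma^\xi$ is admissible, takes its values in $\mathcal K_0^{n+1}$, and has first partial derivatives bounded by a constant. Its $n$-dimensional volume, counted with multiplicity, is at most $(C(n+1))^n$.

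For $K\neq0$ we have, term by term in the Taylor series with respect to $t$,
$$R_Kf(x)=\int_0^\infty e^{-t/h}f\Big(x-\frac t{2\pi iK}\Big)\frac{dt}{2\pi iK}.$$
So $I_g$ is the termwise Laplace transform of a holomorphic germ in the variables $t_j$ attached to the $j\geq 1$ with $K_j\ne0$. By Dirichlet's formula for monomials, $\hat I_g(\zeta)$ is the integral of this germ over the simplex $t_j=\zeta\lambda_j$. The Jacobian matrix of $(x_1,\dots,x_n)$ is triangular. Therefore, for a suitable orientation of $\Pi$,
$$\hat I_g(2\pi i\xi)=\int_{\sigma^\xi}\omega\qquad(|\xi|\le\xi_0).$$

**c) The set $\Omega$.** Suppose that $\mathcal K_0$ projects into $\{|x|\le R\}$. Let $Z$ consist of the marked points and of the points of $S$ of modulus at most $R+3L+2$. Put
$$c_L=2e^{16L/\varrho},\qquad \Omega'=\Big\{\int x\,d\mu:\ \mu\in\mathcal M,\ \|\mu\|\le c_L\Big\},\qquad\Omega=2\pi i\,\Omega' .$$
The set $\Omega$ is finite, contains $0$, and lies in the required group. Moreover
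$$1+c(\nu)\le c_L\quad\Longrightarrow\quad \eta(\nu)\ge\min\Big(\frac\varrho4,\ \mathrm{dist}\Big(\int x\,d\nu,\ \Omega'\Big)\Big). \tag{3.2}$$
Indeed, if $D(\nu)=\|\nu-\mu\|<\varrho/4$, then $\|\mu\|\le c(\nu)+1\le c_L$ and $|\int x\,d(\nu-\mu)|\le D(\nu)$.

**d) Deformation.** View the given path in the $\xi$-plane. Choose a point $\xi^0\ne0$ on it such that the part up to $\xi^0$ lies in $\{|\xi|<\xi_0\}$. Let $\delta>0$ be smaller than $\varrho/4$ and than the distance from the remaining part to $\Omega'$. Subdivide this part into arcs of length at most $\delta/16$, by points $\xi^0,\dots,\xi^P$.

We construct admissible chains $\sigma_k$ of level $\xi^k$, starting from $\sigma_0=\sigma^{\xi^0}$. On $\sigma_0$ we have $\|\nu_{\mathbf x}\|\le|\xi^0|$, so $1+c(\nu_{\mathbf x})\le2$.

Suppose that $1+c(\nu_{\mathbf x})\le c_L$ on $\sigma_k$. By (3.2), $\eta(\nu_{\mathbf x})>\delta$ there. For $u\in\mathbb C$ with $|u|\le\delta/8$, let $\sigma_{k,u}$ be the image of $\sigma_k$ under
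$$\mathbf x\longmapsto\big(x_j+u\,w_{\mathbf x}(x_j)\big)_{0\le j\le n}. \tag{3.3}$$
Each coordinate moves by at most $3|u|$, and by at most half its distance to $Z$. Thus, throughout the construction, the coordinates have modulus at most $R+3L+1$ and move by at most half their distance to $S$. We lift these motions to $\mathcal X$ along straight segments.

The same map $\Psi=\mathrm{id}+u\,w_{\mathbf x}$ acts on all the coordinates of $\mathbf x$, and it fixes the marked points. So the conditions on the facets are preserved, and $\nu_{\mathbf x}$ is replaced by $\Psi_*\nu_{\mathbf x}$. Since $\int w_{\mathbf x}\,d\nu_{\mathbf x}=1$, the chain $\sigma_{k,u}$ is admissible of level $\xi^k+u$.

Define $\sigma_{k+1}$ by taking $u=\xi^{k+1}-\xi^k$. The steps have total length less than $L$. By Lemma 3.2, the bound $1+c\le c_L$ holds at every step.

The chain $\sigma_{k,u}$ is affine in $u$, so $\int_{\sigma_{k,u}}\omega$ is holomorphic for $|u|<\delta/8$. By a), the functions attached to $k$ and $k+1$ agree near $\xi^{k+1}$, and the first one agrees with $\hat I_g$ near $\xi^0$. This is the required continuation.

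**e) Bounds.** Each coordinate is reached from $\mathcal K_0$ by at most $P+1$ segments. Each segment has length at most $1$ and at most half the distance from its origin to $S$. All such points lie in a compact set $\mathcal K\subset\mathcal X$ which does not depend on the scheme.

By Lemma 3.3, the two columns of the real Jacobian matrix of (3.3) which correspond to $x_j$ have norm at most $N_j=C(n+1)^{3/2}\langle\kappa_j\rangle$, where we take $C\ge1$. This matrix is thus the product of a matrix of norm at most $\sqrt{2n+2}$ and of a diagonal matrix in which each $N_j$ occurs twice. So (3.3) multiplies $n$-dimensional volumes by at most
$$(2n+2)^{n/2}\prod_{j=0}^nN_j^2 .$$
There are at most $P+1$ steps, and $P$ does not depend on the scheme. Finally, $|\int_\sigma\omega|$ is at most $\sup|g|$ times the volume of $\sigma$. This gives (3.1). $\square$

### 3.4 Deduction of Theorem 2.1 from Proposition 3.1

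Take $\mathcal A\cup\{x_*\}$ as the set of marked points, and let $\Omega$ be given by Proposition 3.1. Fix a path as in Definition 2.1, with its $A$, $\mathcal K$ and discs. After refining the chain, we may suppose that each point of the discs is reached inside the chain by a path of length at most $L$. Choose $L_1$ strictly between $L$ and the Borel radius of $b$. Put
$$N=m(A+1),\qquad\text{so that}\quad s^N=h^{A+1}.$$

**a) An equation with a small right-hand side.** Let $Y^*$ and $M^*$ be the sums of the terms of degree $<3N$ in $Y$ and $M$. Both $X(Y^*)-\mathcal DY^*$ and $\partial_yX(Y^*)M^*-\mathcal DM^*$ are $O(s^{2N})$. Define $W$ by $Y=Y^*+s^NM^*W$. Then
$$\begin{aligned}s^NM^*\mathcal DW={}&\big[X(Y^*)-\mathcal DY^*\big]+s^N\big[\partial_yX(Y^*)M^*-\mathcal DM^*\big]W\\&+\big[X(Y^*+s^NM^*W)-X(Y^*)-s^N\partial_yX(Y^*)M^*W\big].\end{aligned}$$
As a function of $(x,\tau,s,W)$, the right-hand side is divisible by $s^{2N}$. Hence
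$$\mathcal DW=s^N\mathcal F(x,\tau,s,W),$$
where $\mathcal F$ is smooth near $\mathcal X\times\mathbb T\times\{(0,0)\}$ and holomorphic in $(x,s,W)$.

Expand $\mathcal F=\sum\mathcal F_{\alpha,\kappa}(x,s)W^\alpha e^{2\pi i\kappa\tau}$. Measure the coefficients in $s$ by their supremum on $\mathcal K$. The Cauchy inequalities and the smoothness in $\tau$ give
$$\|\mathcal F_{\alpha,\kappa}\|_{L_1}\le C^{1+|\alpha|}\langle\kappa\rangle^{-A-2}. \tag{3.4}$$
From now on, constants may depend on the path and on $N$.

By (H2), the matrix $Q=\sum_aB_aM^*(a,0,s)$ is invertible at $s=0$. Put
$$\ell_a=Q^{-1}B_aM^*(a,0,s),\qquad b^*=s^{-2N}Q^{-1}\Big(b-\sum_aB_aY^*(a,0,s)\Big).$$
These are power series with finite norm $\|\cdot\|_{L_1}$. They satisfy $\sum\ell_a=\mathrm{Id}$ and $\sum\ell_aW(a,0)=s^Nb^*$.

Let $\mathcal G$ act as $R_K$ on the Fourier mode of index $K$. It is a right inverse of $\mathcal D$, and the formal kernel of $\mathcal D$ is $\mathbb C^d[[s]]$. Therefore
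$$W=s^N\Big[\,b^*+\mathcal G\mathcal F(W)-\sum_a\ell_a\,\big(\mathcal G\mathcal F(W)\big)(a,0)\Big]. \tag{3.5}$$

**b) Expansion in trees.** Iterating (3.5) writes each coordinate of $W(x_*,\tau)$ as a sum over labelled plane rooted trees. A tree with $n$ vertices carries the factor $s^{Nn}$. So only finitely many $n$ contribute to a given power of $s$, and the sums over Fourier indices converge absolutely in each coefficient.

Each vertex stands for a term of one of the three kinds in (3.5). A vertex of the first kind is a leaf. Any other vertex is labelled by a pair $(\alpha,\kappa)$ and has $|\alpha|$ children. Apart from the labels $\kappa$, there are at most $C^n$ labelled trees with $n$ vertices.

Give each vertex of the second or third kind a variable $x_j$, numbering parents before children. For the second kind, $x_j^+$ is the variable of the parent, or $x_*$ at the root. For the third kind, $x_j^+=a$. Let $K_j$ be the Fourier index of the function to which $\mathcal G$ is applied at this vertex. This defines a scheme of order at most $n$. Only children of the second kind depend on $\tau$, so the charge $\kappa_j$ is exactly the label $\kappa$ of the vertex.

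The contribution of the tree is $\sum_ks^kI_{g_k}$, up to a factor of modulus one. Here $g=\sum_ks^kg_k$ is the product of $s^{Nn}$, of coordinates of the $\mathcal F_{\alpha,\kappa_j}(x_j,s)$ and of $b^*$, and of entries of the $\ell_a$. By (2.1) and (3.4),
$$\|g\|_{L_1}\le\frac{C^n}{((A+1)n)!}\prod_j\langle\kappa_j\rangle^{-A-2}.$$

**c) Summation.** Write $k=mj+r$ with $0\le r<m$. The term $s^kI_{g_k}$ contributes the $j$-fold primitive of $\hat I_{g_k}$ to the Borel transform of the component $W^{[r]}$. On our discs this primitive is bounded by $(L^j/j!)\sup|\hat I_{g_k}|$, and
$$L^j/j!\le C\,L_1^{k/m}/\Gamma(1+k/m).$$
Apply (3.1) and sum over $k$, over the labels and over the trees. The total contribution of the trees with $n$ vertices is at most
$$C^n\,\frac{(n+2)^{A(n+1)}}{((A+1)n)!}\le\frac{C_1^n}{n!}.$$
The sum therefore converges uniformly on each disc. On the first disc, its Taylor series is the Borel transform of $W^{[r]}(x_*,\tau)$. So this transform converges and continues along the path.

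Since $Y^*$ and $M^*$ are polynomials in $s$, the same holds for $Y(x_*,\tau,\cdot)$. The auxiliary series $W$ depends on the path, but $Y$ and $\Omega$ do not. $\square$

## 4. The semi-standard map at resonances

### 4.1 Resurgence and summability

Let $\Lambda=e^{2\pi ip/m}$ be a primitive $m$-th root of unity, and let $q=\Lambda(1+t)=\Lambda e^h$. Put
$$G_k=t^{2\lfloor k/m\rfloor}F_k(q),\qquad F^r(t,z)=\sum_{k\equiv r\ (\mathrm{mod}\ m)}G_k\,z^k\quad(0\le r<m).$$
Then
$$F\big(\Lambda(1+t),t^{2/m}z\big)=\sum_{r=0}^{m-1}t^{2r/m}F^r(t,z).$$
For $m=1$ this is the function $F(1+t,t^2z)$ of [MS1].

**Theorem 4.1 (Resurgence at resonances)** *There is a constant $\beta<0$, equal to $-1/2$ if $m=1$, with the following properties.*

*(a) The $G_k$ are holomorphic at $t=0$. Expanding them gives power series $\tilde F^r(t,z)$ in $t$, whose coefficients are holomorphic for $|\beta z^m|<1$, and*
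$$\tilde F^0(0,z)=-\frac2m\log(1-\beta z^m).$$

*(b) For $0<|\beta z^m|<1$, each $\tilde F^r(\cdot,z)$ is $\mathcal L(z)$-resurgent, where*
$$\mathcal L(z)=\frac{2\pi i}{m^2}\Big(\log(\beta z^m)\,\mathbb Z+2\pi i\,\mathbb Z\Big).$$

*(c) For small $|z|$, the Borel–Laplace sums of $\tilde F^r$ along $\mathbb R^+$ and $\mathbb R^-$ exist. They equal $F^r$ in discs $\pm\mathrm{Re}(1/t)>C$, which lie outside and inside the circle $|q|=1$ respectively.*

### 4.2 Small divisors near a resonance

**Lemma 4.1** *There is $C=C(m)$ such that $|G_k|\le C^k$ whenever $0<|h|\le1/(mk)$ or $|\mathrm{Re}(1/h)|\ge m$.*

*Proof:* We count small divisors in the manner of Davie [Da]. By (1.1), $(2-q^k-q^{-k})F_k$ is the coefficient of $z^{k-1}$ in $e^F$. Hence
$$F_k=\sum_T\gamma_T\prod_{v\in T}\big(2-q^{k_v}-q^{-k_v}\big)^{-1}. \tag{4.1}$$
Here $T$ runs over the rooted trees with $k$ vertices, and $k_v$ is the size of the subtree rooted at $v$. The weights $\gamma_T$ are positive, with sum $k^{k-1}/k!\le e^k$.

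Let $\delta_j$ be the distance from $j(2\pi ip/m+h)$ to $2\pi i\mathbb Z$, and let $E=1/(m|h|)$. Then $|2-q^j-q^{-j}|\ge c\min(1,\delta_j)^2$. We use two facts:

(i) if $j\le E$ and $\delta_j<2/m$, then $m$ divides $j$;

(ii) $\delta_j\ge|h|$ for $1\le j\le k$.

Fact (i) holds because $\delta_j\ge2\pi/m-j|h|$ when $m\nmid j$. It implies (ii) for $j\le E$. If $E<j\le k$, then $|\mathrm{Re}\,h|\ge m|h|^2$, and $\delta_j\ge j|\mathrm{Re}\,h|\ge|h|$.

Call $v$ *bad* if $\delta_{k_v}<1/m$, and *large* if in addition $k_v>E$. The *cell* of a bad vertex is its subtree with the subtrees of its bad descendants removed. Cells are disjoint and non-empty. By (i), the size of the cell of $v$ is a multiple of $m$ in two cases:

- $v$ is not large;
- $v$ is large and has exactly one maximal large descendant $u$, with $k_v-k_u\le E$. (Here we use $\delta_{k_v-k_u}<2/m$.)

There are at most $\lfloor k/m\rfloor$ such vertices.

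Consider next the remaining large vertices which have at most one maximal large descendant. Each keeps more than $E$ vertices after the subtree of that descendant, if any, is removed, and these sets are disjoint. So there are at most $k/E$ of them. The large vertices with several maximal large descendants are no more numerous than those with none.

Altogether there are at most $\lfloor k/m\rfloor+2km|h|$ bad vertices. By (ii),
$$|F_k|\le C^k|h|^{-2\lfloor k/m\rfloor-4km|h|}.$$
The lemma follows, since $|h|^{-|h|}$ and $t/h$ are bounded. $\square$

**Lemma 4.2** *Let $G_k(h)$, $k\ge1$, be holomorphic and bounded by $C^k$ on $\{|h|<c/k\}\cup\{|\mathrm{Re}(1/h)|>C\}$. For $|z|<1/(2C)$, expanding the $G_k$ turns $\sum G_kz^k$ into a series in $h$ with coefficients holomorphic in $z$. Its Borel radius tends to infinity as $z\to0$. Its Borel–Laplace sums along $\mathbb R^\pm$ equal $\sum G_kz^k$ in discs $\pm\mathrm{Re}(1/h)>C'$.*

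*Proof:* The coefficient of $h^j$ in $G_k$ is at most $C^k(k/c)^j$. So $\|G_k\|_L\le C^ke^{kL/c}$, and the first two assertions follow.

On the two discs, the Taylor remainder of order $J$ of $G_k$ is at most $(J+2)C^k(2k|h|/c)^J$. For $k|h|\le c/2$ this follows by summing the tail. Otherwise it follows by bounding $G_k$ and the first $J$ terms separately. Summing over $k$ gives a remainder at most $C_1^{J+1}J!\,|h|^J$. Nevanlinna's theorem [MS1, Theorem 3.2] states that such bounds on a disc tangent to the imaginary axis at $0$ imply the Borel–Laplace representation. $\square$

Since $1/h-1/t$ is bounded near $0$, Lemma 4.1 allows us to apply Lemma 4.2 in either variable. This proves (c) and the first assertion of (a).

### 4.3 Reduction to a map close to the identity

We treat the semi-standard and standard maps together. Let $f(v)=-e^v$ or $f(v)=-e^v+e^{-v}$, and put
$$\Phi(v,P)=\big(v+P+\varepsilon f(v),\ P+\varepsilon f(v)\big),\qquad T=\Phi^m-(2\pi ip,0).$$
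Suppose that $v(x)-x$ is $2\pi i$-periodic and, with $\log q=2\pi ip/m+h$, that
$$v(x+\log q)-2v(x)+v(x-\log q)=\varepsilon f(v(x)). \tag{4.2}$$
Setting $P(x)=v(x)-v(x-\log q)$, we get
$$T\big(v(x),P(x)\big)=\big(v(x+mh),P(x+mh)\big). \tag{4.3}$$

For $\varepsilon=0$, $T(v,P)=(v+mP-2\pi ip,P)$. As in Birkhoff's construction of periodic orbits, the implicit function theorem gives $g(v,\varepsilon)=2\pi ip/m+O(\varepsilon)$ and $R(v,\varepsilon)$ such that
$$T(v,g)=(v,g+R).$$

**Lemma 4.3** *We have $R=\varepsilon^mR_m(v)+O(\varepsilon^{m+1})$ with $R_m=c_+e^{mv}+c_-e^{-mv}$, and $c_-=0$ in the semi-standard case. Let $h=s^m$ and $\varepsilon=s^2\bar\varepsilon(s)$, with $\bar\varepsilon$ holomorphic at $0$. In the coordinates $(v,\bar P)$ given by $P=g(v,\varepsilon)+h\bar P$,*
$$T=\mathrm{id}+hG,\qquad G(v,\bar P,0)=\big(m\bar P,\ \bar\varepsilon(0)^mR_m(v)\big),$$
*where $G$ is holomorphic near $\mathbb C^2\times\{0\}$.*

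*Proof:* Each factor $\varepsilon$ in $\Phi$ comes with a factor $e^{\pm v}$. So the coefficient $R_j$ of $\varepsilon^j$ in $R$ is a Laurent polynomial in $e^v$ of degree at most $j$. In the semi-standard case it is a multiple of $e^{jv}$. The form $\Phi^*(P\,dv)-P\,dv$ is the differential of a function periodic in $v$. Hence so is $R\,dv$, and $R_j$ has no constant term.

Let $R_j$ be the first nonzero coefficient, if there is one, and let $y=(v,g(v,\varepsilon))$. Since $T$ commutes with $\Phi$,
$$T\Phi y-\Phi y=\varepsilon^j\big(R_j(v),R_j(v)\big)+O(\varepsilon^{j+1}).$$
Write $\Phi y=(v',g(v',\varepsilon)+u)$. Then $v'=v+2\pi ip/m+O(\varepsilon)$ and $u=O(\varepsilon)$, and the same difference equals
$$\big((m+O(\varepsilon))u,\ R(v',\varepsilon)+O(\varepsilon)u\big).$$
The first coordinates give $u=O(\varepsilon^j)$. The second then give $R_j(v+2\pi ip/m)=R_j(v)$. This proves the first assertion.

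In the coordinates $(v,u)$, where $u=P-g(v,\varepsilon)$, we can write
$$T(v,u)=\big(v+uA_1(v,u,\varepsilon),\ \ R(v,\varepsilon)+uA_2(v,\varepsilon)+u^2A_3(v,u,\varepsilon)\big), \tag{4.4}$$
with $A_1=m$ and $A_3=0$ at $\varepsilon=0$. The Jacobian determinant is $1$, so $A_2=1+A_1(v,0,\varepsilon)\,\partial_vR=1+O(\varepsilon^m)$. Substituting $u=h\bar P$ and $\varepsilon^m=h^2\bar\varepsilon^m$ gives the second assertion. $\square$

### 4.4 End of the proof of Theorem 4.1

Take $\varepsilon=t^{2/m}=s^2\bar\varepsilon(s)$, where $\bar\varepsilon(0)=1$. For $\mathrm{Re}\,x$ sufficiently negative,
$$v(x)=x+\sum_r\varepsilon^r\tilde F^r(t,e^x)$$
is a power series in $s$ which solves (4.2). The leading term of $v(x)-x$ depends only on $e^{mx}$. Hence $u=P-g(v,\varepsilon)$ is $O(s)$. By (4.3) and (4.4), $uA_1=v(x+mh)-v(x)$, so in fact $u=O(h)$. Thus $(v,\bar P)$ is a formal invariant curve in the sense of Section 2.3, in the variable $x/m$.

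By Lemma 4.3, the leading term satisfies $v_0''=c_+e^{mv_0}/m$. This equation has a unique solution such that $v_0-x$ is a power series in $e^x$ without constant term, namely
$$v_0=x-\frac2m\log(1-\beta e^{mx}),\qquad\beta=\frac{c_+}{2m^2}.$$
In particular $G_m=2\beta/m$ at $t=0$. In (4.1) for $k=m$, the divisor at the root is equivalent to $-m^2t^2$, and all the other divisors are positive at $q=\Lambda$. So $\beta<0$, and $\beta=-1/2$ for $m=1$.

Assumption (H1) holds, the singular points being the solutions of $\beta e^{mx}=1$. All the coefficients therefore extend to the half-plane $|\beta e^{mx}|<1$, where they remain periodic. This completes the proof of (a).

Let $z=e^{x_*}$ with $0<|\beta z^m|<1$. Choose a singular point $x^S$ and put $\Delta=x_*-x^S$, so that $\mathrm{Re}\,\Delta<0$. Given $L$, take as boundary data the values of $v$ at the two points
$$a=x_*+j\Delta,\qquad a'=a+\Delta$$
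of the half-plane, with $j$ a large integer. By Lemma 4.2, these data have Borel radius larger than $L$. The variational equation is $w''=c_+e^{mv_0}w$, and its coefficient tends to $0$ on $[a,a']$ as $j\to\infty$. So for large $j$ no nonzero solution vanishes at both points, which is (H2).

The singular points and the points $x_*,a,a'$ all belong to $x^S+\Delta\mathbb Z+\frac{2\pi i}m\mathbb Z$. Theorem 2.2, applied in the variable $x/m$, shows that $v(x_*)$ is $(L,\Omega)$-continuable with
$$\Omega\subset\frac{2\pi i}m\Big(\Delta\mathbb Z+\frac{2\pi i}m\mathbb Z\Big)=\mathcal L(z).$$
As $L$ is arbitrary, $v(x_*)$ is $\mathcal L(z)$-resurgent.

Finally, $\mathcal L(\Lambda z)=\mathcal L(z)$ and $\tilde F^r(t,\Lambda z)=\Lambda^r\tilde F^r(t,z)$. Taking linear combinations over the points $\Lambda^jz$ isolates each $\varepsilon^r\tilde F^r$. By Remark 2.1, we may divide by $\varepsilon^r$ and return to the variable $t$. This proves (b). $\square$

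*Remark 4.1* Singularities do occur. Take $m=1$ and the scaling $F(e^h,h^2z)$, to which the same proof applies. For $h=iy$, each factor $-h^2/(2-q^k-q^{-k})$ equals $y^2/(4\sin^2(ky/2))$, which has non-negative Taylor coefficients. Suppose $-2<z<0$, and keep in (4.1) only the expansion of the factor at the root. This shows that the coefficient of $y^{2j}$, $j\ge1$, is at least
$$(2\pi)^{-2j}\sum_kk^{2j-1}(|z|/2)^k.$$
So the series diverges, and its Borel radius is at most $2\pi\log(2/|z|)$.

## 5. Conclusions and applications

### 5.1 KAM curves of the standard map

Take $f(v)=-e^v+e^{-v}$. With $v=i\theta$, the map $\Phi$ is the standard map. Its KAM curves are described by the Lindstedt series
$$v(x)=x+\sum_{k\ge1}\varepsilon^kV_k(q,e^x).$$
This is the solution of (4.2) which is odd in $x$. Each $V_k$ is a Laurent polynomial in $e^x$, with coefficients rational in $q$.

**Theorem 5.1** *Let $\Lambda$ be a primitive $m$-th root of unity. Substitute $q=\Lambda e^h$, $h=s^m$, $\varepsilon=s^2\bar\varepsilon$, and expand each $V_k$ at $s=0$. The Lindstedt series becomes a power series in $s$. There is $\varepsilon_0>0$ such that all its coefficients converge for $|\bar\varepsilon|<\varepsilon_0$ and $x\in i\mathbb R$. For these $\bar\varepsilon$ and $x$, the series in $s$ is resurgent.*

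*Proof:* Consider the map of Lemma 4.3, with $\bar\varepsilon$ constant. We look for a formal invariant curve, in the variable $x/m$, with
$$v(0)=0,\qquad v(i\pi)=i\pi. \tag{5.1}$$
The leading term must solve $v_0''=\bar\varepsilon^mR_m(v_0)/m$. For $\bar\varepsilon=0$ the solution is $v_0=x$, and (H2) holds. By the implicit function theorem there is a solution satisfying (H2) for $|\bar\varepsilon|<\varepsilon_0$. It is holomorphic in $\bar\varepsilon$, and in $x$ on a fixed neighbourhood of $[-i\pi,i\pi]$. The higher terms solve non-degenerate linear problems, so they are holomorphic on the same domain.

By conservation of energy, the non-constant function $w=e^{mv_0}$ satisfies $w'^2=Q(w)$ with $Q$ a polynomial of degree at most $3$. It is therefore meromorphic on $\mathbb C$, and its zeros and poles form the discrete set required by (H1). The data (5.1) are constant, so Theorem 2.2 shows that this formal curve is resurgent.

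It remains to identify it with the Lindstedt series, which satisfies (5.1) by oddness and periodicity. In the coordinates $(v,P)$, both are solutions of (4.3). Both are power series in $\bar\varepsilon$ whose coefficients are Laurent series in $s$, and both equal $(x,\log q)$ at $\bar\varepsilon=0$.

At the lowest order in $\bar\varepsilon$ where they might differ, the difference $(\dot v,\dot P)$ satisfies
$$\dot P(x+mh)=\dot P(x),\qquad \dot v(x+mh)-\dot v(x)=m\dot P(x).$$
For formal Laurent series in $s$, this forces $\dot P$ to be constant and $\dot v$ to be affine in $x$. By (5.1), both vanish. Periodicity extends the conclusion to all $x\in i\mathbb R$. $\square$

### 5.2 The separatrix of the standard map

The unstable separatrix, whose exponentially small splitting was established in [Ge], is the solution $\theta=4e^x+\sum_{k\ge2}\theta_k(h)e^{kx}$ of
$$\theta(x+h)-2\theta(x)+\theta(x-h)=4\sinh^2(h/2)\,\sin\theta(x).$$

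**Theorem 5.2** *Expanding the $\theta_k$ at $h=0$ gives a series $\tilde\theta(x,h)$ with leading term $4\arctan e^x$. Its coefficients extend to the universal covering of $\mathbb C\setminus(\frac{i\pi}2+i\pi\mathbb Z)$, and it is resurgent at every point $x$ of this covering. If $\mathrm{Re}\,x\ne0$, it is $\mathcal L$-resurgent with*
$$\mathcal L=2\pi i\big(x-\tfrac{i\pi}2\big)\mathbb Z+2\pi^2\mathbb Z.$$
*For $\mathrm{Re}\,x$ sufficiently negative, its Borel–Laplace sum along $\mathbb R^+$ is $\theta$.*

*Proof:* For $k\ge2$, $\theta_k$ is the coefficient of $e^{kx}$ in $\sin\theta-\theta$, multiplied by
$$\frac{\sinh^2(h/2)}{\sinh((k+1)h/2)\,\sinh((k-1)h/2)} .$$
By fact (ii) in the proof of Lemma 4.1, with $m=1$, these factors are uniformly bounded for $|h|\le1/(2k)$ and for $|\mathrm{Re}(1/h)|\ge1$. Comparison with the solution of $\Theta=4z+C(\sinh\Theta-\Theta)$ gives $|\theta_k|\le C_1^k$ there. So Lemma 4.2 applies, and it gives the last assertion.

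The pair $\big(\tilde\theta(x),\,(\tilde\theta(x)-\tilde\theta(x-h))/h\big)$ is a formal invariant curve of a map close to the identity, whose limit equation is $\theta''=\sin\theta$. Its leading term is $4\arctan e^x$, so (H1) holds.

Given $L$, take as boundary data the values of $\tilde\theta$ at two points $a$ and $a+\Delta$, with $\mathrm{Re}\,\Delta\neq0$ and $\mathrm{Re}\,a$ very negative. Their Borel radius exceeds $L$. The variational equation tends to $w''=w$ as $\mathrm{Re}\,a\to-\infty$, and $\sinh\Delta\ne0$, so (H2) holds. Theorem 2.2 gives resurgence. If $\mathrm{Re}\,x\ne0$, choosing $\Delta=x-i\pi/2$ and $a\in x+\Delta\mathbb Z$ gives the lattice. $\square$

### 5.3 What remains open

Our theorems locate the possible singularities on all sheets of the Borel plane. They do not determine which of them occur, or their nature. The bounds of Section 3 also give no exponential estimate at infinity. Summability was proved separately in Theorems 4.1 and 5.2, and it is not claimed in Theorem 5.1.

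In the linear problem, the singularities at one resonance determine the residues at all the others [MS1, Remark 4.2]. For (1.1), the alien derivatives which a nonlinear version of this fact would involve are now well defined, and computing them is the natural next problem.
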